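\documentclass[12pt, reqno, oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}\newcommand{\fA}{\mathfrak A}\newcommand{\fU}{\mathfrak U}
\newcommand{\fZ}{\mathfrak Z}\newcommand{\bT}{\mathbf T}\newcommand{\bV}{\mathbf V}
\newcommand{\bL}{\mathbf L}\newcommand{\EE}{\mathbb E}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\GG}{\mathbb G}
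\newcommand{\dR}{\mathrm{dR}}\newcommand{\red}{\mathrm{red}}\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ran}{Ran}\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\MDisk}{MDisk}\DeclareMathOperator{\fSet}{fSet}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator*{\colim}{colim}
\newcommand{\iHom}{\underline{\Hom}}

\title[Semistable degeneration of chiral algebras]{Semistable degeneration of chiral algebras: Gluing and sewing in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a universal factorization algebra $\cA$ of any dimension $d$ and a proper semistable degeneration of $d$-folds, we construct a factorization algebra on the dual complex whose global sections are the chiral homology of the family, smooth fiber included. Over the special fiber it becomes topological: it is constructible, and on cells of dimension $d$ it is given by a universal $\EE_d$-algebra, which for $d=1$ is the derived Zhu algebra. This gives sewing and gluing formulas for chiral homology in all dimensions, with no finiteness assumption on $\cA$.
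\end{abstract}

\maketitle
\pagestyle{plain}
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

Factorization homology has a topological and an algebraic form. The topological form integrates an $\EE_d$-algebra over a $d$-manifold. It is computed by cutting the manifold into pieces, and this excision property characterizes it~\cite{AF}. The algebraic form, chiral homology, integrates a factorization algebra over a smooth proper variety. It was defined for curves by Beilinson and Drinfeld~\cite{BD}, as a derived version of the dual of conformal blocks, and in all dimensions by Francis and Gaitsgory~\cite{FG}.

The algebraic substitute for cutting is degeneration. For conformal blocks it leads to the Verlinde formula~\cite{TUY,DGT}. Nafcha~\cite{Naf1} recently found a derived version. By integrating over semistable modifications, he extends chiral homology to nodal curves, and writes its value there as a tensor product over an associative algebra $\fZ^0_{\cA}$. When $\cA$ comes from a vertex algebra, $H_0\fZ^0_{\cA}$ is Zhu's algebra~\cite{Naf2,Zhu}.

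Two questions remain. The first, raised in~\cite{Naf1}, is that of \textit{sewing}: one wants a formula which holds away from the singular fiber, and ultimately one for the smooth fiber itself. The second concerns dimension $d>1$, where we know of no gluing formula and no counterpart of $\fZ^0_{\cA}$. There a degeneration has strata of every codimension, so a single relative tensor product cannot be the whole answer. We treat both questions by one construction.

Let $X$ be a proper, strictly semistable family of $d$-folds over $k[[t]]$. Every smooth projective variety over $k((t))$ has such a model after extracting a root of $t$~\cite{KKMS}. We extend scalars to the completed ring $\Lambda$ of Puiseux series, with fraction field $K$, and write $X_K$ and $X_k$ for the two fibers. The dual complex $\Delta$ has a vertex for each component of $X_k$, and a simplex for each set of components with a common point. Let $\cA$ be a universal factorization algebra of dimension $d$ (Definition~\ref{def:univ}).

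\begin{theorem} \label{intro:A}
(Definition~\ref{def:family}, Theorem~\ref{thm:main}) There are a complex of $\Lambda$-modules $\int_{X/\Lambda}\cA$ and a factorization algebra $\cF_X$ on the topological space $\Delta$, with values in ind-objects of $t$-complete complexes, such that
\[\cF_X(\Delta)\simeq\int_{X/\Lambda}\cA,\qquad K\otimes_\Lambda\int_{X/\Lambda}\cA\simeq\int_{X_K}\cA~.\]
\end{theorem}

Here a factorization algebra on $\Delta$ is a multiplicative Weiss cosheaf, as in~\cite{CG}. The theorem therefore expresses the chiral homology of $X_K$ as a colimit of tensor products of local terms $\cF_X(U)$, with $U\subset\Delta$ as small as we like. The local terms are analytic, but the global answer is the algebraic chiral homology, with no completion.

The second result says that this structure becomes topological on the special fiber. Write $\int_{X_k}\cA$ and $\cF_{X,k}$ for the reductions to $k$.

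\begin{theorem} \label{intro:B}
(Theorem~\ref{thm:constr}, Lemma~\ref{lem:local}, Theorem~\ref{thm:torus}, Proposition~\ref{prop:LM}) The factorization algebra $\cF_{X,k}$ is constructible with respect to the simplices of $\Delta$. Thus the chiral homology of the special fiber is a topological factorization homology:
\[\int_{X_k}\cA\simeq\int_\Delta\cF_{X,k}~.\]
Near an open simplex, $\cF_{X,k}$ depends only on the corresponding stratum of $X_k$ and its logarithmic structure. On an open $d$-simplex whose stratum is a point, it is given by an $\EE_d$-algebra $\fZ_{\cA}$ which depends only on $\cA$. This algebra is the integral of $\cA$ over the $d$-th powers of the Losev--Manin spaces. For $d=1$ it is $\fZ^0_{\cA}$ with a unit adjoined.
\end{theorem}

The simplest and the most degenerate cases read as follows.

\begin{theorem}
(Theorem~\ref{thm:gluing}, Theorem~\ref{thm:abelian})
\begin{enumerate}
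\item Suppose $X_k=Y_0\cup_DY_1$ has two components. There is an associative algebra $\fZ_{\cA}(D)$, depending only on $D$ and its normal bundle, and there are modules $\int_{Y_i\setminus D}\cA$, depending only on $(Y_i,D)$, such that
\[\int_{Y_0\cup_DY_1}\cA\simeq\int_{Y_0\setminus D}\cA\underset{\fZ_{\cA}(D)}{\otimes}\int_{Y_1\setminus D}\cA~.\]
\item Suppose $X$ is a Mumford model of a totally degenerate abelian variety. Then $\int_{X_k}\cA$ is the factorization homology of the real torus $(S^1)^d$ with coefficients in $\fZ_{\cA}$, twisted by the action of the period lattice.
\end{enumerate}
\end{theorem}

We prove no finiteness theorem, and we do not claim that the two fibers always have the same homology. The exact statement about the smooth fiber is Theorem~\ref{intro:A}. A numerical comparison, under a finiteness hypothesis, is Corollary~\ref{cor:rank}.

\subsection{Overview}

In Section~\ref{sec:fact} we define universal factorization algebras, and characterize homology by a universal property which also makes sense for non-proper spaces.

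In Section~\ref{sec:moduli} we attach a chart of $X$ to each polytope in $\Delta$, and show that the charts lying over an open subset of $\Delta$ together have homology. We then construct the expansions of $X$ on which configurations of points live.

In Section~\ref{sec:chiral} we construct $\cF_X$, and prove that its reduction is constructible. The proof uses factorization to reduce to configurations of one point, where it is a computation with monomials.

Finally, in Section~\ref{sec:hom} we construct the algebra $\fZ_{\cA}$ and deduce the gluing formulas.

\subsection{Notations and conventions}

Categories are $\infty$-categories and functors are derived, but rings and schemes are classical. We suppress the choice of universes.
\begin{itemize}
\item $k$ is an algebraically closed field of characteristic zero. $\Lambda$ is the $t$-adic completion of $k[t^q:q\in\QQ_{\geq0}]$, a valuation ring with residue field $k$ and fraction field $K$. Subscripts $k$ and $K$ denote base change.
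\item $D(R)$ is the derived category of a ring $R$. A prestack $\cY$ is a functor from rings to spaces, and $\QCoh(\cY)=\lim_{\Spec R\to\cY}D(R)$. The map to the base is always called $p$.
\item $\fSet$ is the category of finite sets and surjections. We include the empty set. This adds a free summand of rank one to chiral homology, and makes our algebras unital. A surjection $\alpha:I\to J$ defines a diagonal map $\delta_\alpha$ from $J$-th powers to $I$-th powers.
\item A \textit{polytope} is the convex hull of a finite nonempty set of rational points. A \textit{complex} is a finite set of polytopes, closed under taking faces, any two of which are disjoint or meet in a common face.
\item A \textit{factorization algebra} on a topological space is an algebra $\cF$ over the operad of open sets and disjoint inclusions, subject to two conditions. First, $\bigotimes_a\cF(U_a)\simeq\cF(\bigsqcup_aU_a)$ for finite disjoint families. Second, $\colim_{V\in\fU}\cF(V)\simeq\cF(U)$ for every Weiss cover $\fU$ of $U$ closed under intersections. A cover is \textit{Weiss} if each finite subset of $U$ lies in one of its members.
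\item A factorization algebra on the support $\Delta$ of a complex is \textit{constructible} if $\cF(U)\to\cF(V)$ is an isomorphism whenever
\begin{equation} \label{eq:he}
U\cap\sigma\to V\cap\sigma\text{ is a homotopy equivalence for every closed cell }\sigma~.
\end{equation}
This holds for an inclusion of conical disks of the same type, so $\cF$ is constructible in the usual sense~\cite{AFT,KSW}. We then write $\int_\Delta\cF=\cF(\Delta)$.
\end{itemize}

\subsection{Relation to previous work}

The idea of evaluating a universal factorization algebra on modifications of a degenerate fiber, and of integrating over the modifications, is Nafcha's~\cite{Naf1}. So is the use of multidisks in this setting, which he credits to Lurie and relates to the work of Cliff~\cite{Cliff}. For coinvariants on curves, formal sewing is studied in~\cite{TUY,DGT,DGK}. The route to sewing proposed in~\cite{Naf1,Naf2} is to trivialize the deformation of the node module. We do not do this, and glue along tubes of positive length instead.

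Murali~\cite{Mur} developed non-archimedean factorization algebras, and interpreted nodal degenerations of curves as non-archimedean gluing. Theorems~\ref{intro:A} and~\ref{intro:B} obtain a theory of this kind and a theory of Nafcha's kind as the two fibers of one object. We do not compare our definitions with Murali's.

Expanded degenerations were introduced by Li~\cite{Li}, and in the normal crossings case by Maulik and Ranganathan~\cite{MR}. Our spaces of configurations are close to those of Mok~\cite{Mok}. The compactness of restriction maps used in Proposition~\ref{prop:tube} is the mechanism of Kiehl's finiteness theorem~\cite{Kie}, and we handle towers of trace class maps as in~\cite{CS}. Gross and Siebert~\cite{GS} compute the coherent cohomology of a toric degeneration from its cell complex, and Lemma~\ref{lem:onepoint} is a statement of that type. Theorem~\ref{intro:B} is in the spirit of the collapse picture of Kontsevich and Soibelman~\cite{KS}.

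\section{Factorization algebras and their homology} \label{sec:fact}

\subsection{Universal factorization algebras}

Fix $d\geq1$.

\begin{definition} \label{def:univ}
For a $k$-algebra $R$, let $\MDisk(R)$ be the following groupoid. An object is a smooth, separated, finitely presented $R$-scheme $Y$ of relative dimension $d$, with a finite set of sections $\Spec R^{\red}\to Y$. A morphism is an isomorphism over $R$ between the formal completions along the unions of the sections, which matches the two sets of sections. Disjoint union makes $\MDisk$ a commutative monoid in prestacks.

A \textit{universal factorization algebra} of dimension $d$ is a system of symmetric monoidal functors $\cA:(\MDisk(R),\sqcup)\to(D(R),\otimes)$, natural in $R$.
\end{definition}

Thus $\cA$ is an object of $\QCoh(\MDisk)$, and we use the same letter for its pullbacks. This is the definition of~\cite{Naf1}, in dimension $d$ and written with left D-modules.

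\begin{example}
For $d=1$, quasi-conformal vertex algebras give examples~\cite{BD,FBZ}. In any dimension there are the algebras of functions on spaces of jets, and the chiral envelopes~\cite{FG} of Lie$^*$ algebras which are natural in the variety, such as those of currents or of vector fields.
\end{example}

\subsection{Chiral homology} \label{sec:alg}

Let $Y$ be proper, flat and finitely presented over a ring $S$. If $E$ is a perfect complex on $Y$, then $\Gamma(Y,E)$ is perfect. Since perfect complexes generate $\QCoh(Y)$, the functor $p^*:D(S)\to\QCoh(Y)$ has a left adjoint $p_\sharp$, with $p_\sharp E=\Gamma(Y,E^\vee)^\vee$ for $E$ perfect. It commutes with base change. The same then holds for any colimit of such schemes.

\begin{definition}
For a smooth proper $d$-fold $Y$ over a field containing $k$, let $\Ran Y=\colim_{\fSet^{\op}}Y^I_{\dR}$, where $Y_{\dR}(R)=Y(R^{\red})$. It maps to $\MDisk$, and the \textit{chiral homology} of $Y$ is $\int_Y\cA=p_\sharp\cA$.
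\end{definition}

The prestack $Y^I_{\dR}$ is a colimit of infinitesimal neighborhoods of diagonals, so this is defined. In terms of right D-modules, $p_\sharp$ is the left adjoint of $p^!$. Hence $\int_Y\cA$ is the chiral homology of~\cite{BD,FG}, together with the summand for $I=\emptyset$.

\subsection{Homology of non-proper prestacks}

Let $\hat D\subset D(\Lambda)$ be the category of derived $t$-complete complexes, with the completed tensor product, and put $\cD=\Ind(\hat D)$. This is a closed symmetric monoidal stable category, and $\hat D\to\cD$ is exact and symmetric monoidal. Perfect complexes are complete, so $D(\Lambda)=\Ind\Perf(\Lambda)$ is a \textit{full} subcategory of $\cD$, closed under colimits. Reduction extends to a symmetric monoidal functor $\cD\to D(k)$, $M\mapsto M_k$. Its right adjoint regards a complex over $k$ as an object of $\hat D$.

A \textit{test algebra} is a nonzero, flat, $t$-adically complete $\Lambda$-algebra. Test algebras are commutative algebras in $\cD$, and are closed under its tensor product. For a prestack $\cY$ over $\Lambda$ put
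\[\cD(\cY)=\lim_{\Spec R\to\cY}\Mod_R(\cD)~,\]
where $R$ runs over test algebras. The colimit-preserving symmetric monoidal functors $D(R)\to\Mod_R(\cD)$ define a functor $\QCoh(\cY)\to\cD(\cY)$, which we omit from the notation.

\begin{definition}
For $E\in\cD(\cY)$ and $M\in\cD$, define $C(\cY,E;M)\in\cD$ by
\[\Hom(L,C(\cY,E;M))=\Hom_{\cD(\cY)}(E\otimes L,p^*M)~.\]
We say that $(\cY,E)$ \textit{has homology} $H\in\cD$ if there is a map $E\to p^*H$ which induces isomorphisms $\iHom(H,M)\simeq C(\cY,E;M)$ for all $M$. For prestacks over $k$ we make the same definition, using $D(k)$ and all nonzero $k$-algebras.
\end{definition}

By a \textit{flat scheme} we mean a flat, separated, finitely presented $\Lambda$-scheme.

\begin{lemma} \label{lem:formal}
\begin{enumerate}
\item Pairs having homology are closed under colimits of prestacks, and homology commutes with these colimits.
\item They are closed under exterior products, and homology is a symmetric monoidal functor on them.
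\item On flat schemes, $C(-,E;M)$ satisfies descent for finite open covers of the special fiber. If $E$ is perfect, then $C(Y,E;M)\simeq\Gamma(Y,E^\vee)^\wedge\otimes M$. If $Y$ is proper, every $E\in\QCoh(Y)$ has homology $p_\sharp E$.
\item Let $\cY$ be a colimit of flat schemes, and let $E\in\QCoh(\cY)$ have homology $H$. Then $(\cY_k,E_k)$ has homology $H_k$, naturally and compatibly with products.
\end{enumerate}
Statements (1) and (2) also hold over $k$.
\end{lemma}

\begin{proof}
(1) holds because $C$ takes colimits of prestacks to limits.

For (2), let $(\cY,E)$ and $(\cY',E')$ have homology $H$ and $H'$. For a test algebra $R$ and $G,G'\in\Mod_R(\cD)$, consider the map
\[\Hom_R(H\otimes G,G')\to\Hom_{\cD(\cY\times\Spec R)}(E\boxtimes G,\cO\boxtimes G')~.\]
If $G=R\otimes L$, both sides are $\Hom(H\otimes L,G')$. Such modules generate $\Mod_R(\cD)$ under colimits, so the map is always an isomorphism. Taking the limit over $\Spec R\to\cY'$ gives
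\[\Hom((E\boxtimes E')\otimes L,p^*M)\simeq\Hom_{\cD(\cY')}(E'\otimes H\otimes L,p^*M)\simeq\Hom(H\otimes H'\otimes L,M)~.\]
Now pairs form a symmetric monoidal category, a morphism being a map $f$ of prestacks with a map $E\to f^*E'$. On pairs having homology, homology is the reflection onto the full subcategory $\cD$ of pairs with $\cY=\Spec\Lambda$. We have shown that it is compatible with products, so it is symmetric monoidal by~\cite[Proposition~2.2.1.9]{HA}. The proof over $k$ is the same.

For (3), let $f_1,\dots,f_n$ generate the unit ideal of a test algebra $R$. Then $R$ is the finite limit in $\hat D$ of the completed localizations at products of the $f_i$. This remains true after tensoring with $M$, which gives descent. The formula for perfect $E$ is clear if $Y=\Spec B$, which on test algebras is represented by $B^\wedge$, and follows in general by descent. If $Y$ is proper, $\Gamma(Y,E^\vee)$ is perfect, hence complete and dualizable. This proves the last claim for perfect $E$, and it extends by colimits.

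For (4), we have $\lim_{\Spec R\to\cY}D(R_k)\simeq\QCoh(\cY_k)$, the limit being over test algebras. Indeed this is clear for affine flat schemes, and extends by descent and colimits. So the universal map reduces to a map $E_k\to p^*H_k$. Taking for $M$ a complex over $k$ shows that the latter is universal.
\end{proof}

\section{Moduli spaces of expansions} \label{sec:moduli}

\subsection{Toroidal families}

Let $N$ be a lattice, and $T$ the torus with characters $\chi^m$, $m\in N^*$. For a polytope $P\subset N_\RR$ put
\[\Lambda[P]=\bigoplus_{m\in N^*}\Lambda e^P_m\subset K[N^*],\qquad e^P_m=t^{-\min_Pm}\chi^m~.\]
Let $\bT_P=\Spec\Lambda[P]$ and $\fA_P=[\bT_P/T]$. We also put $\bT_\emptyset=T_K$, the generic fiber of every $\bT_P$, so that $\fA_\emptyset=\Spec K$. An inclusion $Q\subset P$ gives a map $\bT_Q\to\bT_P$. On the special fibers $k[P]=\Lambda[P]_k$ it is given by
\begin{equation} \label{eq:restr}
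e^P_m\mapsto\begin{cases}e^Q_m&\text{if }\min_Qm=\min_Pm,\\0&\text{otherwise.}\end{cases}
\end{equation}

These schemes come from ordinary toric varieties by flat base change along $k[t^{1/e}]\to\Lambda$, for $e$ sufficiently divisible. The following facts are therefore standard~\cite{Ful,Gub,KKMS}.
\begin{itemize}
\item[(T1)] If $q+m\geq0$ on $P$, with zero set $F$, then $\bT_F\subset\bT_P$ is the open subscheme where $t^q\chi^m$ is invertible. This includes $F=\emptyset$.
\item[(T2)] For a complex $\Sigma$, the $\bT_Q$ with $Q\in\Sigma$ glue to a flat scheme $\bT_\Sigma$. The orbits in its special fiber correspond to the cells of $\Sigma$. If $\Sigma$ has support $P$, then $\pi:\bT_\Sigma\to\bT_P$ is proper and $\pi_*\cO\simeq\cO$. We put $\fA_\Sigma=[\bT_\Sigma/T]$.
\item[(T3)] We have $\fA_{P\times Q}=\fA_P\times\fA_Q$. The stack $\fA_P$ is unchanged by a rational translation of $P$, and by a split embedding of $N$ in a larger lattice.
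\end{itemize}

Fix a polytope $\Pi$, and let $\Pi^m$ be the face on which $m$ is minimal. The closure of the orbit attached to a face $\sigma$ is
\[\bV_\sigma=\Spec\big(k[\Pi]/(e_m^\Pi:\sigma\not\subset\Pi^m)\big)~.\]

\begin{definition}
A \textit{toroidal family} is a nonempty, proper, finitely presented $\Lambda$-scheme $X$ with a smooth map $X\to\fA_\Pi$. The \textit{stratum} $X_\sigma$ is the preimage of $[\bV_\sigma/T]$. The \textit{dual complex} $\Delta\subset\Pi$ is the union of the faces $\sigma$ with $X_\sigma\neq\emptyset$. For a polytope $P$ or a complex $\Sigma$ in $\Pi$, put
\[X[P]=X\times_{\fA_\Pi}\fA_P,\qquad X[\Sigma]=X\times_{\fA_\Pi}\fA_\Sigma~.\]
\end{definition}

These are flat schemes with generic fiber $X[\emptyset]=X_K$. The open subschemes $X[\sigma]$, for $\sigma$ a face in $\Delta$, cover $X$. The power $X^I$ is a toroidal family with polytope $\Pi^I$ and dual complex $\Delta^I$.

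\begin{example}
Let $X$ come from a strictly semistable family over $k[[t]]$, that is, a regular proper flat scheme whose special fiber is a reduced simple normal crossings divisor $Y_0+\dots+Y_n$. The line bundles $\cO(Y_a)$ and their sections define a smooth map
\[X\to[\{x_0\cdots x_n=t\}/\GG_m^n]=\fA_\Pi~,\]
where $\Pi$ is the standard simplex. Its dual complex is the one in the introduction.
\end{example}

As in~\cite{Naf1}, we differentiate only along the fibers of $X[P]\to\fA_P$. Define
\[X[P]_{\dR/}(R)=X[P](R^{\red})\times_{\fA_P(R^{\red})}\fA_P(R)~,\]
and similarly $X[\Sigma]_{\dR/}$ and $X_{\dR/}=X[\Pi]_{\dR/}$.

\begin{lemma} \label{lem:nerve}
There are finite locally free $X$-schemes $X^{n,r}$, for $n,r\geq0$, such that $X[P]_{\dR/}$ is a colimit of the schemes $X^{n,r}\times_XX[P]$, naturally in $P$. In particular
\[C(X[P]_{\dR/},E;M)\simeq\lim_{n,r}C(X[P],E\otimes\cO_{X^{n,r}}^\vee;M)~.\]
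The same holds for $X[\Sigma]$.
\end{lemma}

\begin{proof}
By smoothness, $X[P]\to X[P]_{\dR/}$ is surjective on $R$-points. So the target is the colimit of the \v{C}ech nerve. The $n$-th term of the nerve is the completion along the diagonal of the $(n+1)$-st fiber power of $X[P]$ over $\fA_P$. Take for $X^{n,r}$ the $r$-th neighborhood of the diagonal in the corresponding power of $X$ over $\fA_\Pi$.
\end{proof}

\subsection{Homology over open subsets of the dual complex}

A \textit{sieve} is a set $\cP$ of polytopes in $\Pi$, closed under passing to smaller polytopes. It is \textit{covering} if finitely many of its members cover $\Delta$. For $W\subset\Pi$, let $\cP|W$ consist of the members contained in $W$. For a presheaf $C$ on the poset $\cP$, put $C(\cP)=\lim_{P\in\cP}C(P)$. We say that $C$ \textit{satisfies descent} if
\begin{equation} \label{eq:descent}
C(P)\simeq\lim_{Q\in\Sigma}C(Q)\quad\text{for every $P\in\cP$ and every complex $\Sigma$ with support $P\cap\Delta$.}
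\end{equation}

\begin{lemma} \label{lem:sieve}
Let $C$ be a presheaf on a sieve $\cP$ which satisfies descent.
\begin{enumerate}
\item Let $\cP'\subset\cP$ be a sieve such that, for each $P\in\cP$, finitely many members of $\cP'$ cover $P\cap\Delta$. Then $C(\cP)\simeq C(\cP')$.
\item Let $W$ be open in $\Delta$ or in $\Pi$, and let $\fU$ be an open cover of $W$ closed under intersections. Then $C(\cP|W)\simeq\lim_{V\in\fU}C(\cP|V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A complex is final in the sieve it generates, since a member of that sieve lies in a smallest cell. The sieves generated by the complexes in~\eqref{eq:descent} are stable under restriction to smaller polytopes. Hence $C$ is a sheaf for the topology they generate. A finite cover of $P\cap\Delta$ by polytopes is refined by a complex. So in (1), each $\cP'|P$ covers $P$ in this topology, and $C$ is the right Kan extension of its restriction to $\cP'$.

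For (2), let $\cP'$ be the union of the sieves $\cP|V$. The members of $\fU$ containing a given $P\in\cP'$ form a cofiltered poset, so the right side is $C(\cP')$. Any $P\in\cP|W$ has a subdivision with cells in $\cP'$, by compactness. Now apply (1).
\end{proof}

\begin{proposition} \label{prop:tube}
Let $\cP$ be a covering sieve, and let $E$ be a compatible system of quasi-coherent complexes on the $X[P]$, for $P\in\cP\cup\{\emptyset\}$. Let $W\subset\Delta$ be open.
\begin{enumerate}
\item The pair $(\colim_{P\in\cP|W}X[P],E)$ has homology, denoted $H(W,E)$. It does not change if $\cP$ is replaced by a smaller covering sieve, or $W$ by an open subset $W'\subset\Pi$ with $W'\cap\Delta=W$.
\item If $\fU$ is an open cover of $W$ closed under intersections, then $\colim_{V\in\fU}H(V,E)\simeq H(W,E)$.
\item If $\Sigma\subset\cP$ is a complex with support $\Delta$, then $X[\Sigma]$ is proper and $H(\Delta,E)\simeq p_\sharp(E|_{X[\Sigma]})$.
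\end{enumerate}
The same statements about homology hold for the prestacks $X[P]_{\dR/}$.
\end{proposition}

\begin{proof}
The last sentence follows from the rest by Lemmas~\ref{lem:nerve} and~\ref{lem:formal}(1).

\textit{Step 1: descent.} Put $C(P)=C(X[P],E;M)$. Let $\Sigma$ have support $P\cap\Delta$. The open subschemes $X[P\cap\sigma]$, $\sigma\subset\Delta$, cover $X[P]$. Applying (T2) and flat base change on each, we see that $\pi:X[\Sigma]\to X[P]$ is proper and $\pi_*\cO\simeq\cO$. By Lemma~\ref{lem:formal}(3),
\[C(X[P],E;M)\simeq C(X[\Sigma],E;M)\simeq\lim_{Q\in\Sigma}C(X[Q],E;M)\]
for perfect complexes $E$ on $X[P]$, and then for all $E$ by colimits. So $C$ satisfies descent. Once we know that homology exists, the other assertions follow from Lemmas~\ref{lem:sieve} and~\ref{lem:formal}(3).

Write $W=\bigcup_rW_r$, where $W_r$ is a finite union of polytopes contained in the interior of $W_{r+1}$ relative to $\Delta$. By descent and Lemma~\ref{lem:formal}(3),
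\begin{equation} \label{eq:tower}
C(\cP|W)\simeq\lim_rB_r\otimes M~,\qquad B_r=\Gamma(X[\Sigma_r],E^\vee)^\wedge~,
\end{equation}
provided $E$ is perfect. Here $\Sigma_r\subset\cP$ is any complex with support $W_r$. We may assume that $E$ is perfect. Indeed, we may take $\cP$ to be generated by a complex $\Sigma_0$ with support $\Delta$. Then $E$ glues to $X[\Sigma_0]$, where it is a colimit of perfect complexes.

\textit{Step 2: the map $B_{r+1}\to B_r$ is of trace class.} This means that it is induced by an element of $B_{r+1}^\vee\otimes B_r$, where $B^\vee=\Hom(B,\Lambda)$ and the product is taken in $\hat D$.

Choose a complex $\Sigma\subset\cP$ with support $\Delta$, having subcomplexes $\Sigma_r$ and $\Sigma_{r+1}$ with supports $W_r$ and $W_{r+1}$. Put $Y=X[\Sigma_{r+1}]$, and let $j:X[\Sigma_r]\to Y$ be the inclusion. Let $\Sigma'$ consist of the cells disjoint from $W_r$, and put $Z=X[\Sigma]\setminus X[\Sigma']$. This is a closed subset of the proper scheme $X[\Sigma]$, with quasi-compact complement, and it contains $X[\Sigma_r]_k$. If a cell meets $W_r$, its relative interior meets $W_{r+1}$, so it belongs to $\Sigma_{r+1}$. Hence $Z\subset Y$.

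Put $B=\Gamma(Y,E^\vee)$. For $G\in\QCoh(Y)$ supported on $Z$, multiplication gives a map
\[\Gamma(Y,G)\to\Hom(B,\Gamma(Y,G\otimes E^\vee))~.\]
If $G$ is perfect, then $G\otimes E^\vee$ extends by zero to a perfect complex on $X[\Sigma]$. So its sections are perfect, and the target is $B^\vee\otimes_\Lambda\Gamma(Y,G\otimes E^\vee)$. The category of complexes supported on $Z$ is compactly generated by its perfect objects~\cite[Theorem~6.8]{Rou}. Passing to colimits, we get for every $G$ supported on $Z$ a lift of multiplication to
\[\Gamma(Y,G)\to B^\vee\otimes_\Lambda\Gamma(Y,G\otimes E^\vee)~.\]
Take for $G$ the fiber of $j_*\cO\to j_*\cO[1/t]$, which is supported on $Z$, and complete. We obtain a map $\Gamma(X[\Sigma_r],\cO)^\wedge\to B_{r+1}^\vee\otimes B_r$. The image of $1$ induces the restriction map.

\textit{Step 3: existence.} There are natural maps $B_r\otimes M\to\iHom(B_r^\vee,M)$. Contraction with the element of Step 2 gives a map $\iHom(B_{r+1}^\vee,M)\to B_r\otimes M$, whose composites with the natural maps are the transition maps of the two towers. So the towers have the same limit, and~\eqref{eq:tower} becomes
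\[C(\cP|W)\simeq\iHom(\colim_rB_r^\vee,M)~.\]
This is an isomorphism of $\cD$-enriched functors of $M$. By the Yoneda lemma, $\colim_rB_r^\vee$ is the homology.
\end{proof}

\subsection{Expansions}

From now on $X\to\fA_\Pi$ has relative dimension $d$. We write points of $\Pi^I$ as $(u_i)_{i\in I}$.

\begin{definition} \label{def:adm}
A polytope $P\subset\Pi^I$ is \textit{admissible} if for all $i,j\in I$ there is an $m\in N^*$ such that $m(u_i-u_j)>0$ at every point of $P$ with $u_i\neq u_j$. In that case $P_{ij}=P\cap\{u_i=u_j\}$ is a face of $P$, or is empty.
\end{definition}

Admissibility passes to smaller polytopes, to projections, and to images and preimages under the maps $\delta_\alpha$. Fix a basis $(m_a)$ of $N^*$, and let $\Sigma_I$ be the complex obtained by cutting the faces of $\Delta^I$ by the hyperplanes $m_a(u_i)=m_a(u_j)$. Its cells are admissible, with $m=\sum\pm m_a$. So the admissible polytopes form a covering sieve for $X^I$.

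For $P\subset\Pi^I$, let $Y_{P,i}=\fA_P\times_{\fA_\Pi}X$, formed using the $i$-th projection $\fA_P\to\fA_\Pi$. Then $X^I[P]$ is the fiber product of the $Y_{P,i}$ over $\fA_P$.

\begin{lemma} \label{lem:expansion}
If $P$ is admissible, the $Y_{P,i}$ glue, along the parts lying over the $\fA_{P_{ij}}$, to a smooth and separated family $Y_P\to\fA_P$ of relative dimension $d$. If $\delta_\alpha(Q)\subset P$, then $Y_P$ pulls back to $Y_Q$. For $I'\subset I$, the union of the $Y_{P,i}$ with $i\in I'$ is the pullback of $Y_{\pr_{I'}P}$.
\end{lemma}

We call $Y_P$ the \textit{expansion} of $X$ over $\fA_P$. Its generic fiber is $X_K$.

\begin{proof}
We work $T^I$-equivariantly over $\bT_P$, and write $z_i\in\bT_\Pi$ for the projections of $z\in\bT_P$. Let $\tilde X=X\times_{\fA_\Pi}\bT_\Pi$, a $T$-torsor over $X$ with an equivariant map $\phi:\tilde X\to\bT_\Pi$. Then
\[Y_{P,i}=\{(z,x)\in\bT_P\times\tilde X:\phi(x)=z_i\}~.\]
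All the monomials $\chi_i^m/\chi_j^m$ are regular on $\bT_{P_{ij}}$. They define a map $g_{ij}:\bT_{P_{ij}}\to T$, with $z_i=g_{ij}z_j$ and $g_{ij}g_{jl}=g_{il}$. We glue $Y_{P,j}$ to $Y_{P,i}$ by $x\mapsto g_{ij}x$. Smoothness and the two compatibilities are clear from this description.

For separatedness, we show that the overlap is closed in $Y_{P,i}\times_{\bT_P}Y_{P,j}$. It lies in the closed subscheme of triples $(z,x,x')$ such that $x$ and $x'$ have the same image in $X$. There $x=gx'$ for a unique $g\in T$, and the overlap is defined by $z\in\bT_{P_{ij}}$ and $g=g_{ij}(z)$. Take $m$ as in Definition~\ref{def:adm}. By (T1), the function $f=\chi_i^m/\chi_j^m$ is regular on $\bT_P$, and is invertible exactly on $\bT_{P_{ij}}$. The closed condition $\chi^m(g)=f(z)$ holds on the overlap, and it forces $z\in\bT_{P_{ij}}$. Once it is imposed, $g=g_{ij}(z)$ is a closed condition.
\end{proof}

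An $R$-point of $X^I[P]_{\dR/}$ is a map $\Spec R\to\fA_P$ together with sections $x_i:\Spec R^{\red}\to Y_{P,i}$. Regarding them as sections of $Y_P$, we get for admissible $P$ a map
\begin{equation} \label{eq:classify}
X^I[P]_{\dR/}\to\MDisk~.
\end{equation}
By Lemma~\ref{lem:expansion}, these maps are compatible with inclusions of polytopes and with diagonals.

\section{Chiral algebras on expansions} \label{sec:chiral}

\subsection{The factorization algebra on the dual complex}

The map $\delta_\alpha$ sends cells of $\Sigma_J$ to cells of $\Sigma_I$. The expansions over the cells of $\Sigma_I$ glue, and so do the maps~\eqref{eq:classify}.

\begin{definition} \label{def:family}
Let $\Ran(X/\Lambda)=\colim_{I\in\fSet^{\op}}X^I[\Sigma_I]_{\dR/}$. By Lemma~\ref{lem:nerve} it is a colimit of proper flat schemes, so we may define
\[\int_{X/\Lambda}\cA=p_\sharp\cA\in D(\Lambda),\qquad\int_{X_k}\cA=k\otimes_\Lambda\int_{X/\Lambda}\cA~.\]
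\end{definition}

We now localize this construction on $\Delta$.

\begin{definition}
For an open subset $U\subset\Delta$, let
\[\Conf_I(U)=\colim_{P\subset U^I\text{ admissible}}X^I[P]_{\dR/}~,\qquad\Ran_X(U)=\colim_{I\in\fSet^{\op}}\Conf_I(U)~.\]
\end{definition}

Equivalently, $\Ran_X(U)$ is the colimit over the category $\cJ(U)$ of pairs $(I,P)$ with $P\subset U^I$ admissible. A morphism $(J,Q)\to(I,P)$ is a surjection $\alpha:I\to J$ with $\delta_\alpha(Q)\subset P$. We evaluate these prestacks only on algebras with $t$ in their Jacobson radical. These include the test algebras and the $k$-algebras.

\begin{lemma} \label{lem:space}
For pairwise disjoint open subsets $U_a\subset V$ there are maps
\[\prod_a\Ran_X(U_a)\to\Ran_X(V)\]
lying over the disjoint union of multidisks. They make $\Ran_X$ an algebra over the operad of open sets, in prestacks over $\MDisk$. They are isomorphisms when $V=\bigsqcup U_a$.
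\end{lemma}

\begin{proof}
Let $(I_a,P_a)\in\cJ(U_a)$, and put $I=\bigsqcup I_a$ and $P=\prod P_a$. If $i$ and $j$ lie in different $I_a$, the polytopes $\pr_iP$ and $\pr_jP$ are disjoint, so they are separated by a hyperplane. Hence $P$ is admissible and $P_{ij}=\emptyset$. By (T3),
\[X^I[P]_{\dR/}=\prod_aX^{I_a}[P_a]_{\dR/}~.\]
Consider an $R$-point of this prestack. For $i,j$ as above, the locus in $\Spec R$ where $x_i$ meets $x_j$ is closed, by Lemma~\ref{lem:expansion}. It lies over $\fA_\emptyset$, so $t$ is invertible on it. Since $t$ is in the Jacobson radical, the locus is empty. The open embeddings of the pullbacks of the $Y_{P_a}$ in $Y_P$ therefore identify the multidisk of the point with the disjoint union of the multidisks of its factors. These identifications are canonical, and compatible with iterated products and with the morphisms of $\cJ$. Passing to colimits gives the algebra structure.

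Suppose $V=\bigsqcup U_a$. Polytopes are connected, so $(I,P)\in\cJ(V)$ determines a partition $I_a=\{i:\pr_iP\subset U_a\}$. The functor $(I,P)\mapsto(I_a,\pr_{I_a}P)_a$ is left adjoint to the product functor $\prod\cJ(U_a)\to\cJ(V)$. The latter is therefore final.
\end{proof}

\begin{theorem} \label{thm:main}
For each open $U\subset\Delta$, the pair $(\Ran_X(U),\cA)$ has homology $\cF_X(U)$. These objects form a factorization algebra on $\Delta$ with values in $\cD$, and
\[\cF_X(\Delta)\simeq\int_{X/\Lambda}\cA,\qquad K\otimes_\Lambda\int_{X/\Lambda}\cA\simeq\int_{X_K}\cA~.\]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:tube} to $X^I$ and the sieve of admissible polytopes. It shows that $(\Conf_I(U),\cA)$ has homology $H(U^I,\cA)$. Hence $\cF_X(U)=\colim_IH(U^I,\cA)$ exists.

Since $\cA$ is symmetric monoidal, so is the functor $\cY\mapsto(\cY,\cA)$ from prestacks over $\MDisk$ to pairs. By Lemmas~\ref{lem:space} and~\ref{lem:formal}(2), $\cF_X$ is an algebra over the operad of open sets, and takes disjoint unions to tensor products.

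Let $\fU$ be a Weiss cover of $U$, closed under intersections. For nonempty $I$, the sets $V^I$ with $V\in\fU$ cover $U^I$ and are closed under intersections. By Proposition~\ref{prop:tube}(2), $\colim_VH(V^I,\cA)\simeq H(U^I,\cA)$. This also holds for $I=\emptyset$, because $\fU$ is cofiltered. Taking the colimit over $I$ gives Weiss descent.

To compute $\cF_X(\Delta)$, we may use for each $I$ the sieve generated by $\Sigma_I$. These sieves are compatible with diagonals, so Proposition~\ref{prop:tube}(3) gives the first isomorphism. The generic fiber of $\Ran(X/\Lambda)$ is $\Ran X_K$ with its usual map to $\MDisk$, so base change gives the second.
\end{proof}

In particular, $\int_{X/\Lambda}\cA$ does not depend on the basis used to define $\Sigma_I$.

\subsection{Constructibility}

By Lemma~\ref{lem:formal}(4), the reduction $\cF_{X,k}(U)$ is the homology of $(\Ran_X(U)_k,\cA)$. Throughout this subsection we fix open subsets $U\subset V$ of $\Delta$ satisfying~\eqref{eq:he}. We begin with configurations of one point.

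\begin{lemma} \label{lem:onepoint}
If $E$ is a quasi-coherent complex on $X$ or on $X_{\dR/}$, then $H(U,E)_k\to H(V,E)_k$ is an isomorphism.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nerve} we may assume $E\in\QCoh(X)$. An $N^*$-graded $k[\Pi]$-module $G$ defines a sheaf on $\fA_{\Pi,k}$, and by flat pullback a sheaf on $X_k$. Let $h(G)$ be the complex of maps from $E_k$ to this sheaf. For $W$ open in $\Pi$, the linear dual of $H(W\cap\Delta,E)_k$ is
\[C(W)=\lim_{P\subset W}h(k[P])~.\]

Let $k[P]'\subset k[P]$ be the image of $k[\Pi]$, and put $C'(W)=\lim_{P\subset W}h(k[P]')$. By~\eqref{eq:restr}, $k[P]'$ is spanned by the $e^P_m$ such that $P$ meets $\Pi^m$.

We first compute $C'$. In $k[\Pi]$, the product $e_me_{m'}$ is zero if $\Pi^m\cap\Pi^{m'}$ is empty. Otherwise it is $e_{m+m'}$, and $\Pi^{m+m'}=\Pi^m\cap\Pi^{m'}$. So the dimension of $\Pi^m$ defines a finite filtration of $k[\Pi]$ by ideals. The associated graded is a sum of modules $G_\tau$ indexed by the faces $\tau$, where $G_\tau$ is spanned by the $e_m$ with $\Pi^m=\tau$. The module $G_\tau$ is supported on $\bV_\tau$, so $h(G_\tau)=0$ unless $\tau\subset\Delta$. The associated graded of $k[P]'$ is the sum of the $G_\tau$ with $P\cap\tau\neq\emptyset$. Since $P\cap\tau$ is empty or contractible, $h(k[P]')$ has a finite filtration, natural in $P$, with associated graded
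\[\bigoplus_{\tau\subset\Delta}\Gamma(P\cap\tau,h(G_\tau))~.\]
Here $\Gamma$ denotes cochains with constant coefficients. Each summand satisfies descent in $P$. By Lemma~\ref{lem:sieve}(2), its limit over $P\subset W$ is a sheaf in $W$. This limit agrees with $\Gamma(W\cap\tau,h(G_\tau))$ for convex $W$, hence for all $W$. Thus $C'$ is a sheaf, and has a finite filtration with associated graded
\begin{equation} \label{eq:gr}
W\mapsto\bigoplus_{\tau\subset\Delta}\Gamma(W\cap\tau,h(G_\tau))~.
\end{equation}

Next we show that $C'\to C$ is an isomorphism. Both are sheaves, so we may assume that $W$ is convex. Then the polytopes in $W$ have a cofinal sequence, each contained in the interior of the next relative to $\Pi$. Let $Q$ lie in the interior of $P$. If $\min_Qm=\min_Pm$, then $m$ has a local minimum on $\Pi$ at a point of $Q$. This is a global minimum, so $P$ meets $\Pi^m$. By~\eqref{eq:restr}, the map
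\[k[P]/k[P]'\to k[Q]/k[Q]'\]
is therefore zero. Hence the cofiber of $C'(W)\to C(W)$ is the limit of a tower with zero transition maps, and vanishes.

Now extend $U\subset V$ to an inclusion of open subsets of $\Pi$. By~\eqref{eq:he}, it induces an isomorphism on~\eqref{eq:gr}, and so on $C$.
\end{proof}

For $|I|>1$ the sheaf $\cA$ is defined only on admissible charts, so the lemma does not apply to it. We use factorization to compare it with sheaves to which the lemma does apply.

\begin{theorem} \label{thm:constr}
The factorization algebra $\cF_{X,k}$ is constructible, and $\int_{X_k}\cA\simeq\int_\Delta\cF_{X,k}$.
\end{theorem}

\begin{proof}
The second claim follows from the first and Theorem~\ref{thm:main}. In this proof all prestacks are over $k$. Call $E\in\QCoh(\Conf_I(V))$ \textit{good} if
\[\Hom_{\Conf_I(V)}(E,\cO)\to\Hom_{\Conf_I(U)}(E,\cO)\]
is an isomorphism. Good objects form a stable subcategory. For $I'\subset I$, let $\cA_{I'}$ be the value of $\cA$ on the multidisk defined by the sections $x_i$, $i\in I'$. It suffices to show that $\cA_I$ is good for every $I$. We prove by induction on $|I|$ that every finite tensor product $E$ of sheaves $\cA_{I'}$ is good. The case $I=\emptyset$ is trivial.

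\textit{Exterior products.} Suppose that each $I'$ is a singleton. Then $E$ is pulled back from an exterior product $\boxtimes_iE_i$ of sheaves on $X_{\dR/}$, defined over $\Lambda$. It is therefore defined on all charts. By Proposition~\ref{prop:tube}(1), we may compute its homology using all polytopes in $U^I$, and among these the products are final. By Lemma~\ref{lem:formal}(2), the homology is $\bigotimes_iH(U,E_i)_k$, and likewise for $V$. So $E$ is good by Lemma~\ref{lem:onepoint}.

\textit{Diagonals.} Let $\alpha:I\to J$ be a surjection which is not a bijection. Let $Z_\alpha$ be the locus where $x_i=x_{i'}$ whenever $\alpha(i)=\alpha(i')$. It is closed by Lemma~\ref{lem:expansion}. Write $\Gamma_{Z_\alpha}$ for local cohomology. We claim that $\Gamma_{Z_\alpha}E$ is good.

On a noetherian scheme with a closed subset $Z$, we have
\[\Hom(\Gamma_ZE,\cO)\simeq\Hom_{Z^\wedge}(E,\cO)~,\]
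where $Z^\wedge$ is the formal completion~\cite{GM}. By Lemma~\ref{lem:nerve}, $\Conf_I(U)$ is a colimit of schemes of finite type over $k$, so the same holds for it.

Consider a point of $X^I[P]_{\dR/}$ in the completion along $Z_\alpha$. Its sections $x_i$ and $x_{i'}$ are equal when $\alpha(i)=\alpha(i')$. So it lies over the open substack $\fA_F$, where $F=P\cap\delta_\alpha(\Pi^J)$. By (T3) we have $\fA_F=\fA_Q$ with $Q=\delta_\alpha^{-1}P$. Thus the completion of this chart is $X^J[Q]_{\dR/}$, and is empty if $Q$ is. On polytopes which meet the diagonal, $P\mapsto\delta_\alpha^{-1}P$ is right adjoint to $\delta_\alpha$, hence final. It follows that the completion of $\Conf_I(U)$ along $Z_\alpha$ is $\Conf_J(U)$, and likewise for $V$. The sheaf $\cA_{I'}$ restricts there to $\cA_{\alpha(I')}$. So the claim follows from the induction hypothesis.

\textit{The general case.} Let $Z$ be the union of the $Z_\alpha$, and $j$ the inclusion of its complement. The $Z_\alpha$ are closed under intersections, so $\Gamma_ZE$ is good by Mayer--Vietoris. Let $E'$ be obtained from $E$ by replacing each factor $\cA_{I'}$ by $\bigotimes_{i\in I'}\cA_{\{i\}}$. Away from $Z$ the sections are disjoint, so factorization gives $j^*E\simeq j^*E'$. We get exact triangles
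\[\Gamma_ZE\to E\to j_*j^*E,\qquad\Gamma_ZE'\to E'\to j_*j^*E~.\]
The objects $\Gamma_ZE$, $\Gamma_ZE'$ and $E'$ are good. Hence so is $E$.
\end{proof}

\section{Chiral homology for degenerations} \label{sec:hom}

\subsection{Higher algebra structure}

The \textit{open star} of a face $\sigma\subset\Delta$ is the union of the relative interiors $\tau^\circ$ of the faces $\tau\supset\sigma$ in $\Delta$.

\begin{lemma} \label{lem:local}
Over the open star of $\sigma$, the special fibers of the expansions depend only on the map $X_\sigma\to[\bV_\sigma/T]$. Hence so does the restriction of $\cF_{X,k}$.
\end{lemma}

\begin{proof}
Suppose $\pr_iP$ lies in the open star. A face $\Pi^m$ which meets $\pr_iP$ contains $\sigma$. By~\eqref{eq:restr}, the $i$-th projection $\fA_{P,k}\to\fA_\Pi$ factors through $[\bV_\sigma/T]$. So $(Y_{P,i})_k$ is a base change of $X_\sigma$, and the gluing maps of Lemma~\ref{lem:expansion} involve only the torsor $\tilde X$ over $X_\sigma$.
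\end{proof}

In the semistable case, this map records the variety $X_\sigma$, its boundary divisors, the normal line bundles of the components containing it, and the relation among them given by $t$.

\begin{remark}
Suppose $\Delta$ is simplicial and $\dim\sigma=r$. Push $\cF_{X,k}$ forward along the barycentric retraction of the open star onto $\sigma^\circ\simeq\RR^r$. The preimage of a disk meets each face containing $\sigma$ in a contractible set, and misses the other faces. By Theorem~\ref{thm:constr} the result is locally constant. Locally constant factorization algebras on $\RR^r$ define $\EE_r$-algebras~\cite[Theorem~5.4.5.9]{HA}. So every stratum of codimension $r$ in $X_k$ carries an $\EE_r$-algebra.
\end{remark}

For $r=d$ there is a universal model. Let $N$ have rank $d$. The construction of $\Ran_X$ uses only that $X$ is separated, so it applies to $X=\bT_\Pi$. In that case $X^I[P]=\bT_P$, and $Y_{P,i}$ is the $i$-th tautological $T$-torsor over $\fA_P$. Neither depends on $\Pi$. We obtain prestacks $\Ran_T(U)$ for all open $U\subset N_\RR$. The construction is equivariant for $T(K)\rtimes GL(N)$, where $T(K)$ acts on $N_\RR$ by translations through the valuation.

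\begin{theorem} \label{thm:torus}
\begin{enumerate}
\item The pairs $(\Ran_T(U),\cA)$ have homology. They define a factorization algebra $\cF_T$ on $\RR^d$, whose reduction $\cF_{T,k}$ is locally constant.
\item Let $X$ be a toroidal family, and $\sigma$ a face of dimension $d$ such that $X_\sigma$ is a point. A choice of toric coordinates at that point identifies $\cF_X$ with $\cF_T$ over $\sigma^\circ$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first prove (2) at the level of prestacks over $\MDisk$. By (T3) we may write $\fA_\sigma=[\bT_\sigma/T]$ with $T$ of rank $d$. Trivialize the $T$-torsor on an affine neighborhood $X'\subset X[\sigma]$ of the point $X_\sigma$. This gives a map $\phi:X'\to\bT_\sigma$, which is the choice of coordinates. Consider
\[X'\times T\to\bT_\sigma\times T,\qquad(x,g)\mapsto(g\phi(x),g)~.\]
It is a map of smooth $\bT_\sigma$-schemes, and an isomorphism on the fibers over the fixed point. So it is \'etale along that fiber. It differs from $\phi\times\mathrm{id}$ by an automorphism, so after shrinking $X'$ the map $\phi$ is \'etale.

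For admissible $P\subset(\sigma^\circ)^I$, the maps $X\leftarrow X'\to\bT_\sigma$ induce \'etale maps of expansions. By Lemma~\ref{lem:local} they are isomorphisms on special fibers. Let $Y'\to Y$ be the pullback of one of them to a test algebra $R$. Any finite $R$-algebra is henselian along $t$. So any map to $Y$ from a finite $R$-scheme lifts uniquely to $Y'$. This applies to a section over $R^{\red}$, and to every closed subscheme of $Y$ or $Y'$ supported on finitely many such sections. Thus $Y'\to Y$ is a bijection on sections, and an isomorphism on completions along finite sets of sections. Hence $\Ran_X(U)\simeq\Ran_T(U)$ over $\MDisk$ for $U\subset\sigma^\circ$, on test algebras and on $k$-algebras, compatibly with products.

For (1), blow up a closed point of $\mathbb P^1_{k[[t]]}$ and take the $d$-th power. This is a toroidal family with $\Delta=[0,1]^d$, whose deepest stratum is a point. Using the automorphisms $t^q\mapsto t^{nq}$ of $\Lambda$ and translations, we can make the cube contain any bounded subset of $\RR^d$ in its interior. So on bounded open sets, (1) follows from Theorems~\ref{thm:main} and~\ref{thm:constr}. Since polytopes are compact, $\Ran_T$ commutes with increasing unions, and the general case follows.
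\end{proof}

\begin{definition}
Let $\fZ_{\cA}=\cF_{T,k}(\RR^d)$ be the $\EE_d$-algebra defined by $\cF_{T,k}$.
\end{definition}

This algebra has a description in terms of proper varieties. For nonempty $I$, the hyperplanes $m_a(u_i)=m_a(u_j)$ define a complete fan in $N_\RR^I/N_\RR$. Let $\bL_I$ be its toric variety over $k$. It is the $d$-th power of the Losev--Manin space~\cite{LM}. The torus $T^I$ acts on it, with the diagonal acting trivially. Over $[\bL_I/T^I]$, glue the $i$-th and $j$-th tautological $T$-torsors over the open set where all the $\chi_i^m/\chi_j^m$ are regular. The proof of Lemma~\ref{lem:expansion} shows that the result is separated. So the de Rham prestack $(\bL_I)_{\dR/}$ of $\bL_I$ relative to $[\bL_I/T^I]$ maps to $\MDisk$.

\begin{proposition} \label{prop:LM}
There is an isomorphism
\[\fZ_{\cA}\simeq k\oplus\colim_{I\neq\emptyset}p_\sharp\big(\cA|_{(\bL_I)_{\dR/}}\big)~.\]
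For $d=1$ the second summand is the algebra $\fZ^0_{\cA}$ of~\cite{Naf1}, and this is an isomorphism of associative algebras.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:tube}(1), we may compute $\fZ_{\cA}$ using only the polytopes $P$ contained in some cone $c\subset N_\RR^I$ of the arrangement. For these, the monomials $\chi^m$ with $m\in c^\vee$ define an equivariant map from $\bT_{P,k}$ to the affine chart $\Spec k[c^\vee]$ of $\bL_I$. The expansion $Y_P$ is pulled back along it. So we get maps to $(\bL_I)_{\dR/}$ over $\MDisk$, compatible with diagonals. As in Lemma~\ref{lem:nerve}, it suffices to show that
\[\Hom_{\bL_I}(E,\cO)\to\lim_P\Hom_{\bT_{P,k}}(E,\cO)\]
is an isomorphism for every $E\in\QCoh(\bL_I)$.

Let $c_r$ be the intersection of $c$ with the cube of radius $r$ about the origin. The right side is $\lim_c\lim_r\Hom_{k[c^\vee]}(E,k[c_r])$. If $m\in c^\vee$, its minimum on $c_r$ is zero for all $r$. Otherwise the minimum is strictly decreasing in $r$. By~\eqref{eq:restr}, the maps $k[c^\vee]\to k[c_r]$ are injective, and their cokernels have zero transition maps. So the right side is $\lim_c\Hom_{k[c^\vee]}(E,k[c^\vee])$, which is the left side by Zariski descent.

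Let $d=1$. Then $\bL_I$ classifies chains of projective lines with two marked ends and $I$ light points, with at least one light point on each component. The torus acts on the universal chain, and the complement of the nodes and ends is the union of the orbits of the light points. This is our glued family. Moving the light points infinitesimally on a fixed chain is the action of the formal group of $T^I$. Hence $(\bL_I)_{\dR/}$ is the prestack $(\overline{\mathcal M}_{0,2,I})_{\dR/}$ of~\cite{Naf1}, and the second summand is the complex which defines $\fZ^0_{\cA}$ in~\cite[Section~5.1]{Naf1}, written with left D-modules.

For $d=1$ every admissible polytope lies in a cone, so the comparison map is defined on all of $\Ran_T(U)_k$. Let $U<V$ be intervals, $P\subset U^I$ and $Q\subset V^J$. The ratios $\chi_j/\chi_i$, for $i\in I$ and $j\in J$, vanish on $\bT_{P\times Q,k}$. So the map from this chart to $\bL_{I\sqcup J}$ is the concatenation of the two chains. Thus the comparison map takes the products of Lemma~\ref{lem:space} to the join product, which defines the multiplication of $\fZ^0_{\cA}$.
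\end{proof}

\subsection{Gluing and sewing formulas}

Let $\ell:\Delta\to[0,1]$ be the restriction of an affine function which takes the value $0$ or $1$ at each vertex of $\Delta$. In the semistable case, this is a partition of the components of $X_k$ into two groups. For an interval $J$ open in $[0,1]$, write $\cF J=\cF_X(\ell^{-1}J)$.

\begin{theorem} \label{thm:gluing}
There is an isomorphism in $\cD$
\begin{equation} \label{eq:sewing}
\int_{X/\Lambda}\cA\simeq\colim_{0<s_1<\dots<s_n<1}\cF[0,s_1)\otimes\cF(s_1,s_2)\otimes\dots\otimes\cF(s_n,1]~.
\end{equation}
The colimit is over nonempty finite subsets of $(0,1)$, along the maps which delete points. On the special fiber, $\cF(0,1)_k$ is an associative algebra, and
\begin{equation} \label{eq:gluing}
\int_{X_k}\cA\simeq\cF[0,1)_k\underset{\cF(0,1)_k}{\otimes}\cF(0,1]_k~.
\end{equation}
If $X$ is semistable and $X_k=Y_0\cup_DY_1$, the algebra depends only on $D$ and its normal bundle in $Y_0$. The two modules depend only on $(Y_0,D)$ and $(Y_1,D)$ respectively.
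\end{theorem}

\begin{proof}
The pushforward $\ell_*\cF_X$ is a factorization algebra on $[0,1]$. The complements of the nonempty finite subsets of $(0,1)$ form a Weiss cover, closed under intersections. So~\eqref{eq:sewing} follows from Theorem~\ref{thm:main}.

On a face $\sigma$, the function $\ell$ is equal to $0$, equal to $1$, or surjective. For an interval $J$, the set $\sigma\cap\ell^{-1}J$ is therefore convex, and whether it is empty depends only on which endpoints $J$ contains. By Theorem~\ref{thm:constr}, $\ell_*\cF_{X,k}$ inverts inclusions of intervals with the same endpoints of $[0,1]$. For such a factorization algebra, the value on $(0,1)$ is an associative algebra, the values on $[0,1)$ and $(0,1]$ are modules over it, and the global sections are their relative tensor product~\cite{AF,Mat}. This is~\eqref{eq:gluing}.

With two components, $\Delta=[0,1]$. The maps of Lemma~\ref{lem:local} are then the maps $Y_i\to[\mathbb A^1/\GG_m]$ classifying the divisor $D$, and the map $D\to B\GG_m$ classifying its normal bundle.
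\end{proof}

Inverting $t$ in~\eqref{eq:sewing} gives a formula for the chiral homology of the smooth variety $X_K$. Reducing it modulo $t^n$ gives a sewing formula in $D(\Lambda/t^n)$ on each infinitesimal neighborhood of the special fiber.

We turn to abelian varieties. Let $T$ have rank $d$, and let $\Gamma\subset T(K)$ be the period lattice of a totally degenerate abelian variety. By a \textit{Mumford model} we mean a strictly semistable model $X$ obtained, as in~\cite{Mum}, from a $\Gamma$-periodic unimodular triangulation of $N_\RR$ which descends to a simplicial complex on $N_\RR/\Gamma$. Thus the completion of $X$ is the quotient by $\Gamma$ of the completed toric scheme of the triangulation, and $\Delta=N_\RR/\Gamma$.

\begin{theorem} \label{thm:abelian}
For a Mumford model, $\cF_{X,k}$ is the descent to $N_\RR/\Gamma$ of the $\Gamma$-equivariant factorization algebra $\cF_{T,k}$. In particular it is locally constant with fiber $\fZ_{\cA}$, and $\int_{X_k}\cA$ is its factorization homology over the real torus.
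\end{theorem}

\begin{proof}
Let $\sigma$ be a simplex of $\Delta$ and $\tilde\sigma$ a lift. Then $X[\sigma]_k=\bT_{\tilde\sigma,k}$. The components of the special fiber are cut out by monomials with product $t$, so the map to $\fA_{\sigma,k}\simeq\fA_{\tilde\sigma,k}$ is the quotient map. These identifications are compatible with faces.

Let $U\subset\Delta$ be an open subset with a lift $\tilde U\subset N_\RR$. A polytope in $U^I$ lies in a product of simplices, and lifts to a polytope in $\tilde U^I$. By the above, the two have the same expansion over $k$. This identifies $\Ran_X(U)_k$ with the colimit defining $\Ran_T(\tilde U)_k$, restricted to polytopes which lie in products of simplices. By Proposition~\ref{prop:tube}(1), the restriction does not change homology. The resulting isomorphism $\cF_{X,k}(U)\simeq\cF_{T,k}(\tilde U)$ is compatible with products, and a change of lift changes it by the action of $\Gamma$.
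\end{proof}

Finally, we record the numerical comparison between the two fibers.

\begin{corollary} \label{cor:rank}
Suppose that the homology modules of $\int_{X/\Lambda}\cA$ are finitely presented. Then
\[\dim_KH_i\int_{X_K}\cA\ \leq\ \dim_kH_i\int_\Delta\cF_{X,k}~,\]
with equality if $\int_\Delta\cF_{X,k}$ has no homology in degrees $i-1$ and $i+1$.
\end{corollary}

\begin{proof}
Since $\Lambda$ is a valuation ring, the $i$-th homology module is a sum of $a_i$ copies of $\Lambda$ and $b_i$ nonzero modules $\Lambda/t^q$. By Theorem~\ref{thm:main} the left side is $a_i$. By Theorem~\ref{thm:constr} and the universal coefficient sequence, the right side is $a_i+b_i+b_{i-1}$. Vanishing in degrees $i\pm1$ forces $b_i=b_{i-1}=0$.
\end{proof}

\end{document}
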